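# Quantum Cohomology of Periodic Slices of the Affine Grassmannian

Claude

*Autonomous unpublished manuscript*

**Abstract.** A resolved slice of the affine Grassmannian parametrizes chains of minuscule Hecke modifications. Closing the chain into a circle gives a moduli space of multiplicative Higgs bundles, which plays the role of the Coulomb branch for a four-dimensional ADE quiver gauge theory. We construct stable envelopes for this space and prove that its quantum connection is the Knizhnik–Zamolodchikov–Bernard connection, including the heat equation. We then prove a mirror theorem: its $J$-function is given by residues of powers of the Schur index integrand. In particular, the Schur index of the gauge theory is an integer combination of generating functions for rational curves in the Coulomb branch.

## 1. Introduction

### 1.1. Overview

Maulik and Okounkov [MO] introduced stable envelopes and used them to compute the quantum cohomology of Nakajima quiver varieties. These varieties are Higgs branches of three-dimensional gauge theories. For ADE quivers, the Coulomb branches are slices of the affine Grassmannian. Danilenko computed multiplication by divisors in the stable basis of the resolved slices [D1]. He then identified their quantum connection with the trigonometric Knizhnik–Zamolodchikov connection [D2]. Thus curve counts in slices give conformal blocks on a cylinder, a fact used in Aganagic's approach to link homology [A].

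In this paper we obtain conformal blocks on a torus. They are governed by the Knizhnik–Zamolodchikov–Bernard (KZB) equations [B, FW]. This system has infinite rank because of its dynamical variables, and it includes a heat equation for the modulus of the torus.

The space $\mathcal X$ that produces it parametrizes closed chains of minuscule Hecke modifications on $\mathbb P^1$. We call it a *periodic slice*. It is glued from infinitely many copies of an ordinary resolved slice. Its torus fixed points $p$ are closed paths in the coweight lattice, and the position of a path is Fourier dual to the dynamical variable. Our main formula, Theorem 4.4, is

$$
D*\operatorname{Stab}(p)=D|_p\operatorname{Stab}(p)-\hbar\sum_{\beta}(D\cdot\beta)\Big[\sum_{\alpha>0}\Omega^\beta_\alpha+\frac{\zeta^\beta}{1-\zeta^\beta}\Big(\sum_\alpha\Omega^\beta_\alpha-r_\beta\Big)\Big]\operatorname{Stab}(p).
$$

Here $\alpha$ runs over the roots of the group, and $\beta$ runs over the positive roots of an affine root system of type $A$. The sums are expansions of theta quotients, and the formula identifies the quantum connection with KZB. The proof has three steps.

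- We deform $\mathcal X$ to a space of difference connections. Flops of this family move every real root $\beta$ to a simple root.
- For a simple root, the computation takes place in an ordinary slice. The classical term is then given by [D1], and the quantum term by localization.
- The imaginary roots have no counterpart in ordinary slices. We determine their contribution from the commutativity of quantum multiplication.

Moduli spaces of this kind were studied in [HM, EP], and they are related to periodic monopoles [CH]. Up to reduction by a torus, Nekrasov and Pestun [NP] identify them with the Coulomb branches of conformal four-dimensional quiver theories on a circle.

On the Higgs side, such a theory has a Schur index [GRRY], which is the contour integral of a product $\Phi$ of theta functions. Theorem 5.1 expresses the restrictions $J_p$ of the $J$-function of $\mathcal X$ as iterated residues of powers of $\Phi$. This determines $J_p$ for all values of the parameters. The first power gives

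$$
J_p\big|_{\kappa=1}=\prod_\beta(1-\zeta^\beta)^{-r_\beta(p)},
$$

and Corollary 5.3 expands the Schur index in these functions.

This is a four-dimensional analogue of the equality between curve counts and characters in the quantum Hikita conjecture [KMP, DKK]. In four dimensions, [SXY] matches modules over vertex algebras with fixed loci in Coulomb branches, and [JT] studies the quantum cohomology of ordinary Hitchin systems. Powers of the Schur integrand appear in [DR]. We are not aware of an earlier identification of KZB with a quantum connection.

The reduction to walls in a deformation is due to Braverman, Maulik and Okounkov [BMO], and it was applied to slices in [D2]. The construction of stable envelopes by specialization follows [MO, §3.7]. Besides standard facts on loop groups and Gromov–Witten theory, we use two results of [D1], the flatness of KZB, and the integral solutions of Felder and Varchenko [FV]. Each is stated where it is needed. The physical interpretation is not used in the proofs.

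### 1.2. Structure

Section 2 constructs periodic slices, and Section 3 constructs their stable envelopes. Section 4 computes quantum multiplication, and Section 5 proves the mirror theorem. The technical geometric proofs are in Appendix A, and the root system computations are in Appendix B.

## 2. Periodic slices of the affine Grassmannian

### 2.1. Representation-theoretic notation

- $G$ is a simple, simply-laced complex group of adjoint type. It has a maximal torus and Borel subgroup $A\subset B$, Weyl group $W$ and Coxeter number $h$. We put $\mathfrak a=\operatorname{Lie}A$.
- $\Lambda$ is the coweight lattice. We identify roots with coroots by the invariant form with $(\alpha,\alpha)=2$. The root lattice is $Q$, and $\nu\le\nu'$ means $\nu'-\nu\in Q_+$.
- $T=A\times\mathbb C^\times_\hbar$, where the coordinate $t$ on $\mathbb P^1$ has weight $\hbar$. Thus $H_T^*(pt)=\mathbb C[a,\hbar]$ with $a\in\mathfrak a$. Its fraction field is $\mathbb K$. A root $\alpha$ also denotes the linear function $(\alpha,a)$.
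- $\lambda_1,\dots,\lambda_l$ are nonzero dominant minuscule coweights whose sum lies in $Q$. In particular $l\ge2$. We extend the sequence periodically and put $n=(\rho,\sum_{i=1}^l\lambda_i)$.
- $V_i$ is the representation of the Langlands dual Lie algebra with highest weight $\lambda_i$. It has a basis $v_\Delta$, $\Delta\in W\lambda_i$, in which the Chevalley generators have entries $0$ and $1$. Root vectors are normalized by $(e_\alpha,e_{-\alpha})=1$.
- $V[0]$ is the zero weight space of $V_1\otimes\dots\otimes V_l$.

### 2.2. Construction

Let $\mathfrak m\cong\mathbb C^{l+1}$ be the space of sequences $(m_i)_{i\in\mathbb Z}$ whose differences $b_i=m_{i+1}-m_i$ are $l$-periodic. The torus $T$ scales it with weight $-\hbar$. Put $\tau(t)=t+b_1+\dots+b_l$, and fix a regular element $g_\infty\in A$.

Let $\widetilde{\mathcal X}\to\mathfrak m$ be the moduli stack of the following data:

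- $G$-bundles $P_i$ on $\mathbb P^1$, for $i\in\mathbb Z$, framed at $\infty$;
- isomorphisms $P_{i-1}\cong P_i$ away from $m_i$, which respect the framings and have relative position $\lambda_i$ at $m_i$;
- isomorphisms $\tau^*P_{i+l}\cong P_i$, which are compatible with the previous ones and equal $g_\infty$ at $\infty$.

The **periodic slice** $\mathcal X$ is the fiber over $0\in\mathfrak m$. The torus $A$ acts by changing the framings, and $\mathbb C^\times_\hbar$ acts by loop rotation.

Let $G_1,B_1,A_1$ be the kernels of evaluation at $\infty$ in $G[[t^{-1}]]$, $B[[t^{-1}]]$, $A[[t^{-1}]]$. All $P_i$ agree on the formal disk at $\infty$. A trivialization there extending the framing turns the periodicity isomorphism into an element $g\in g_\infty G_1$. Changing the trivialization by $u\in G_1$ replaces $g$ by $u^{-1}g\,\tau^*u$.

**Lemma 2.1.** *There is a trivialization in which $g\in g_\infty A_1$, and it is unique up to $A_1$. If $g\in g_\infty B_1$ initially, then the required change $u$ lies in $B_1$.*

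*Proof.* Taking $u=\exp(\xi t^{-j})$ adds $(1-\operatorname{Ad}g_\infty^{-1})\xi$ to the coefficient of $t^{-j}$ in $\log(g_\infty^{-1}g)$ and preserves the earlier coefficients. This operator vanishes on $\mathfrak a$ and is invertible on each root space. All statements follow by induction on $j$. ∎

Fix such a trivialization. The coefficient of $t^{-1}$ in $\log(g_\infty^{-1}g)$ does not depend on the choice, so it defines an $A$-invariant map $\mu\colon\widetilde{\mathcal X}\to\mathfrak a$.

The bundles $P_i$ become points $L_i$ of the thick Grassmannian $G((t^{-1}))/G[t]$, with $L_i=g\,\tau^*L_{i+l}$. The lattice $\Lambda$ acts on $\widetilde{\mathcal X}$ by the **translations**

$$
(L_i,\ g)\mapsto(t^\nu L_i,\ t^\nu g\,\tau^*t^{-\nu}).
$$

They commute with $A$ and normalize $T$, acting on equivariant parameters by $a\mapsto a+\hbar\nu$.

Let $U_0$ be the open locus where $P_0$ is trivial. Its translate $U_\nu$ is given by the condition $L_0\in t^\nu G_1G[t]$.

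**Proposition 2.2.**

1. *$U_0$ is smooth over $\mathfrak m$, and its fiber over $0$ is the resolved slice $\mathbf{Gr}^{(\lambda_1,\dots,\lambda_l)}_0$, of dimension $2n$. It is projective over an affine variety that loop rotation contracts to a point.*
2. *The charts $U_\nu$ cover $\widetilde{\mathcal X}$, which is a smooth separated scheme. Every finite union of charts is quasi-projective.*

*Proof.* On $U_0$ the framing extends uniquely to a trivialization of $P_0$. The chains $P_1,\dots,P_l$ then form the Beilinson–Drinfeld convolution variety, a tower of flag varieties over $\mathfrak m$. The periodicity isomorphism exists exactly when $P_l$ is trivial, and it is then unique. So $U_0$ is the preimage of the big cell under the convolution map, which proves (1). Part (2) is proved in Appendix A.1. ∎

### 2.3. Group action and line bundles

Let $\mathcal P$ be the set of $l$-periodic sequences $p=(\Sigma_i)_{i\in\mathbb Z}$ in $\Lambda$ whose steps $\Delta_i=\Sigma_i-\Sigma_{i-1}$ lie in $W\lambda_i$. We think of $p$ as a closed path. Let $n_\alpha(p)$ be the number of steps in a period with $(\alpha,\Delta_i)=1$. Then $n_\alpha=n_{-\alpha}$ and $\sum_{\alpha>0}n_\alpha=n$.

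For $k\in\mathbb Z/l$ put

$$
\mathcal L_k=\det R\Gamma\big(\mathbb P^1,\operatorname{ad}P_k(-\infty)\big)^{-1},\qquad D_k=\tfrac1{2h}c_1^T(\mathcal L_k),\qquad E_k=D_k-D_{k-1}.
$$

On $U_0$, the class $D_k$ is the pullback of $c_1^T(\mathcal O(1))$ from the $k$th affine Grassmannian.

**Proposition 2.3.** *We have $\widetilde{\mathcal X}^A=\mathcal P\times\mathfrak m$, and $p$ lies in the chart $U_\nu$ exactly when $\nu=\Sigma_0$. The weights of $T_p\mathcal X$ have the form $\alpha+j\hbar$. The multiplicity of such a weight is half the number of crossings of the path with the hyperplane $(\alpha,\cdot)=j+\frac12$. Moreover,*

$$
D_k|_p=(\Sigma_k,a)+\tfrac\hbar2|\Sigma_k|^2,\qquad \mu(p,m)=-\sum_{k\in\mathbb Z/l}b_k\Sigma_k. \tag{1}
$$

*Proof.* The fixed points in a tower of flag varieties are the sequences of steps $\Delta_i$. The bundle $P_l$ is trivial exactly when $\sum\Delta_i=0$. For $\Sigma_0=0$, the multiplicities are given by [D1, Theorem 2.12], which counts the crossings directed toward the origin. The general case follows by translation.

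At the point $p$, the summands of $\operatorname{ad}P_k$ with roots $\pm\alpha$ contribute $2(\alpha,\Sigma_k)\alpha+\hbar(\alpha,\Sigma_k)^2$ to the weight of $\mathcal L_k$. Summing over $\alpha>0$ gives the first formula. The second follows from

$$
g=g_\infty\,(t/\tau(t))^{\Sigma_0}\prod_{i=1}^l(\tau(t)-m_i)^{-\Delta_i}. \qquad ∎
$$

Besides translations, we use two other symmetries.

**Rotation.** Shifting the index $i$ rotates the sequence $(\lambda_i)$. So every statement about $P_0$ holds for each $P_k$. In particular, $P_k$ defines another cover by slices, whose members we call *$k$-charts*.

**Flops.** Over $b_k\ne0$, the modifications at $m_k$ and $m_{k+1}$ commute. Exchanging them in every period gives a $T$-equivariant isomorphism $s_k$ onto the corresponding open set of the family with $\lambda_k$ and $\lambda_{k+1}$ exchanged. It exchanges the steps $\Delta_k$ and $\Delta_{k+1}$ of a fixed point. Since relative determinants are local, it replaces $\mathcal L_k$ by $\mathcal L_{k-1}\mathcal L_{k+1}\mathcal L_k^{-1}$.

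### 2.4. Attracting sets and rational curves

Let $Z_p$ be the set of points whose limit under the cocharacter $\rho(c)$, as $c\to0$, lies in $p\times\mathfrak m$. It is an affine bundle over $\mathfrak m$, of codimension $n$ in $U_{\Sigma_0}$.

Write $p'\le p$ if $\Sigma_k(p')\le\Sigma_k(p)$ for all $k$. Call $\mathcal S\subset\mathcal P$ *bounded* if the coweights $\Sigma_0(p)$, for $p\in\mathcal S$, lie below finitely many coweights.

**Proposition 2.4.** *If $\mathcal S$ is a bounded lower set, then $Z_{\mathcal S}=\bigcup_{p\in\mathcal S}Z_p$ is closed.*

The *degree* of a curve $C$ is the vector $\beta=(D_k\cdot C)_{k\in\mathbb Z/l}$. Let $\mathfrak m_\beta\subset\mathfrak m$ be the hyperplane $\sum\beta_kb_k=0$.

**Proposition 2.5.** *Let $f$ be a nonconstant genus zero stable map to $\widetilde{\mathcal X}$ of degree $\beta$.*

1. *$\beta$ is a nonzero vector of nonnegative integers, $f$ lies over $\mathfrak m_\beta$, and $\deg f^*T\widetilde{\mathcal X}=0$.*
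2. *If $f$ meets $U_\nu$, then it lies in the union of the $U_{\nu'}$ with $|\nu'-\nu|\le\sqrt2\,\beta_0$.*
3. *The evaluation maps $\overline{\mathcal M}_{0,j}(\widetilde{\mathcal X},\beta)\to\widetilde{\mathcal X}$ are proper.*

The proofs are in Appendices A.2 and A.3. By Proposition 2.5, the curves of bounded degree that meet a given chart lie in a smooth quasi-projective variety. The usual definition of the quantum product by pushforward therefore applies. So do the usual proofs of associativity, the divisor and string equations, and virtual localization [GP].

## 3. Stable envelopes

### 3.1. Definition and first properties

Define

$$
\operatorname{Stab}(p)=[\overline{Z_p}]\in H_T^{2n}(\widetilde{\mathcal X}),\qquad \epsilon_p=\prod_{\alpha>0}(-\alpha)^{n_\alpha(p)}.
$$

We record classes on $\widetilde{\mathcal X}$ and on $\mathcal X$ by their restrictions to $\mathcal P$. Let $\mathcal H$ be the space of functions $\mathcal P\to\mathbb K$ with bounded support.

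**Proposition 3.1.**

1. *$\operatorname{Stab}(p)|_p$ is the product of the repelling weights. It equals $\epsilon_p$ modulo $\hbar$.*
2. *$\operatorname{Stab}(p)|_{p'}$ vanishes unless $p'\le p$. It is divisible by $\hbar^r$, where $r$ is the dimension of the span of the vectors $\Sigma_k(p)-\Sigma_k(p')$.*
3. *Every element of $\mathcal H$ is uniquely a sum $\sum c_p\operatorname{Stab}(p)$ with bounded support. For a class of degree $2n+2j$ supported on some $Z_{\mathcal S}$, the $c_p$ are homogeneous polynomials of degree $j$.*
4. *In a $k$-chart of $\mathcal X$ containing $p$, the class $\operatorname{Stab}(p)$ is the Maulik–Okounkov stable envelope for the dominant chamber and the polarization $\epsilon$.*

*Proof.* Part (1) is clear, and the vanishing in (2) follows from Proposition 2.4. On $\overline{Z_p}$ we have $\mu=\mu(p,m)$. By formula (1), this closure meets $p'\times\mathfrak m$ inside a linear subspace of codimension $r$. A class on $\mathfrak m$ supported on such a subspace is divisible by $\hbar^r$.

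A bounded set contains finitely many points above any given point. So triangularity gives the first claim in (3). If $p$ is maximal in $\mathcal S$, then $Z_p$ is open in $Z_{\mathcal S}$, and its equivariant Borel–Moore homology is free on $[Z_p]$. Subtracting a polynomial multiple of $\operatorname{Stab}(p)$ therefore removes $Z_p$ from the support. Each coefficient is reached after finitely many such steps.

For (4), the attracting set of a chart is closed in that chart. The normalization and degree axioms follow from (1) and (2). The uniqueness argument of [MO, §3.3] now applies. ∎

In particular, the restriction matrix of the stable basis is diagonal and invertible modulo $\hbar$, with coefficients in $\mathbb C(a)$.

### 3.2. Roots and operators

Let $\mathbf 1_k$, $k\in\mathbb Z/l$, be the coordinate vectors in the lattice of degrees, and put $\delta=\sum\mathbf 1_k$. The *real roots* are

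$$
[i,j)=\sum_{i\le k<j}\mathbf 1_k,\qquad i<j,\quad i\not\equiv j\pmod l.
$$

The *imaginary roots* are the vectors $j\delta$ with $j\ge1$. Together they form the set $\widehat R_+$ of positive roots of affine type $A_{l-1}$, each counted once. The flop $s_k$ acts on degrees as the simple reflection $\beta_k\mapsto\beta_{k-1}+\beta_{k+1}-\beta_k$.

Introduce a variable $\mathbf x\in\mathfrak a$, and write $y^\nu=e^{(\nu,\mathbf x)}$. We identify $\mathcal H$ with a space of $V[0]$-valued series by

$$
\operatorname{Stab}(p)\longleftrightarrow y^{a/\hbar+\Sigma_0}\,v_{\Delta_1}\otimes\dots\otimes v_{\Delta_l}. \tag{2}
$$

Define operators $\Omega^\beta_\alpha$ and diagonal operators $r_\beta$ by

$$
\begin{aligned}
\beta&=[i,j): & \Omega^\beta_\alpha&=y^{-\beta_0\alpha}e^{(i)}_{-\alpha}e^{(j)}_\alpha, & r_\beta(p)&=(\lambda_i,\lambda_j)-(\Delta_i,\Delta_j),\\
\beta&=j\delta: & \Omega^\beta_\alpha&=y^{-j\alpha}n_\alpha, & r_\beta(p)&=2n.
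\end{aligned}
$$

Tensor indices are read modulo $l$. In both cases $\Omega^\beta_\alpha$ sends $p$ to a multiple of the path $p-\beta\alpha=(\Sigma_k-\beta_k\alpha)_k$. For real $\beta$, the coefficient depends only on $\alpha$ and the two steps that change.

For $\Delta\in W\lambda_i$ and $\Delta'\in W\lambda_j$, let $R(\Delta,\Delta')$ be the set of roots $\alpha$ with $(\alpha,\Delta)=1$ and $(\alpha,\Delta')=-1$. Two such roots have nonnegative inner product, because $\Delta$ is minuscule. For $\alpha$ in this set, put

$$
\Gamma_\alpha=\{\gamma\in R(\Delta,\Delta'):(\gamma,\alpha)=1\},\qquad \sigma_\alpha=\prod_{\gamma\in\Gamma_\alpha}\operatorname{sgn}(\gamma)\operatorname{sgn}(\gamma-\alpha).
$$

The following lemma is proved in Appendix B.

**Lemma 3.2.**

1. *$e_{-\alpha}v_\Delta\otimes e_\alpha v_{\Delta'}=\sigma_\alpha\,v_{\Delta-\alpha}\otimes v_{\Delta'+\alpha}$.*
2. *There are signs $\eta(\lambda)$, indexed by the minuscule coweights, such that always $(-1)^{|\Gamma_\alpha|}=\eta(\lambda_i)\eta(\lambda_j)$.*
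3. *The function $\sum_{\alpha\in R(\Delta,\Delta')}\prod_{\gamma\in\Gamma_\alpha}\frac{\gamma}{\gamma-\alpha}$ takes the value $(\lambda_i,\lambda_j)-(\Delta,\Delta')$ at some point of $\mathfrak a$ where no denominator vanishes.*

We put $\eta(\beta)=\prod_{k=1}^l\eta(\lambda_k)^{\beta_k-\beta_{k-1}}$. This character is invariant under flops, and $\eta(\delta)=1$.

Suppose that $p'=p-\mathbf 1_k\alpha$ with $\alpha\in R(\Delta_k,\Delta_{k+1})$, and translate so that $\Sigma_{k-1}=0$. By Proposition 2.3, the weights at $p$ consist of $\gamma$ and $-\hbar-\gamma$ for $\gamma\in R(\Delta_k,\Delta_{k+1})$, together with a part independent of $\Sigma_k$. Passing to $p'$ reflects this set of roots in $\alpha$. So, apart from a common summand $\mathsf N$, the weights are

$$
\begin{aligned}
T_p\mathcal X&:\quad \alpha,\ -\hbar-\alpha,&&\gamma,\ -\hbar-\gamma,\\
T_{p'}\mathcal X&:\quad -\alpha,\ -\hbar+\alpha,&&\gamma-\alpha,\ -\hbar-\gamma+\alpha,
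\end{aligned}
\qquad \gamma\in\Gamma_\alpha. \tag{3}
$$

In particular,

$$
\epsilon_p\prod_{\gamma\in\Gamma_\alpha}\frac{\gamma-\alpha}{\gamma}=\sigma_\alpha\epsilon_{p'}. \tag{4}
$$

### 3.3. Reduction to simple roots

**Lemma 3.3.** *Let $\omega$ be an equivariant class with supports in a closed set that meets $p'\times\mathfrak m$ inside $\mathfrak m_\beta$. Suppose that $\beta$ is not a multiple of $\mathbf 1_k$. Then $\hbar^{-1}\omega|_{p'}$ modulo $\hbar$ depends only on the restriction of $\omega$, as a class with supports, to the open set $b_k\neq0$.*

*Proof.* The restriction of $\omega$ to $p'\times\mathfrak m$ is the pushforward of a class $r\in H_T^*(\mathfrak m_\beta)=\mathbb C[a,\hbar]$. Hence $\omega|_{p'}=-\hbar r$. The value $r|_{\hbar=0}$ is the $A$-equivariant restriction of $r$ to any point of $\mathfrak m_\beta$. We can choose this point with $b_k\ne0$. ∎

Such a coefficient can therefore be computed after the flop $s_k$.

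If $\beta\ge0$ is not a multiple of $\delta$, then $2\beta_k>\beta_{k-1}+\beta_{k+1}$ for some $k$, and $s_k$ decreases $\sum\beta_j$. So a sequence of flops allowed by Lemma 3.3 takes $\beta$ either to a vector with a negative entry, or to a multiple of some $\mathbf 1_k$. The second case occurs exactly when $\beta$ is a multiple of a real root.

### 3.4. Classical multiplication

Below, $D$ is a linear combination of the $D_k$.

**Proposition 3.4.** *We have*

$$
D\cup\operatorname{Stab}(p)=\Big[D|_p-\hbar\sum_{\beta\ \mathrm{real}}(D\cdot\beta)\sum_{\alpha>0}\Omega^\beta_\alpha+\hbar(D\cdot\delta)M_0\Big]\operatorname{Stab}(p),
$$

*where $M_0$ is a translation-invariant matrix of constants with zero diagonal.*

*Proof.* By Proposition 3.1, the coefficient of $\operatorname{Stab}(p')$ for $p'\ne p$ is a linear form divisible by $\hbar$. Write it as $\hbar c$. Restriction to $p'$ gives

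$$
\hbar c\,\epsilon_{p'}\equiv(D|_{p'}-D|_p)\operatorname{Stab}(p)|_{p'}\pmod{\hbar^2}.
$$

By Proposition 3.1(2), we have $c=0$ unless $p'=p-\beta\xi$, with $\beta\ge0$ primitive and $\xi\in Q_+$. In that case

$$
c\,\epsilon_{p'}\equiv-(D\cdot\beta)\,(\xi,a)\,\hbar^{-1}\operatorname{Stab}(p)|_{p'}\pmod\hbar .
$$

The terms with $\beta=\delta$ define $M_0$.

For the other terms we apply Section 3.3. Flops preserve attracting sets, the vector $\xi$ and the polarization. If $\beta$ acquires a negative entry, then the transformed points violate $p'\le p$, and $c=0$.

It remains to treat $\beta=\mathbf 1_k$. Both points then lie in one $(k-1)$-chart, where [D1, Theorem 3.23] applies. In this case that theorem says that $\operatorname{Stab}(p)|_{p'}$ vanishes modulo $\hbar^2$ unless $\xi$ is a positive root $\alpha$, and that then

$$
\operatorname{Stab}(p)|_{p'}\equiv\frac\hbar\alpha\,\epsilon_p\prod_{\gamma\in\Gamma_\alpha}\frac{\gamma-\alpha}\gamma\pmod{\hbar^2}.
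$$

By (4) we get $c=-(D\cdot\beta)\sigma_\alpha$. Lemma 3.2(1) finishes the proof. ∎

## 4. Quantum multiplication

### 4.1. Two-point operators

Let $Q_\beta\omega=\mathrm{ev}_{2*}\big(\mathrm{ev}_1^*\omega\cap[\overline{\mathcal M}_{0,2}(\widetilde{\mathcal X},\beta)]^{\mathrm{vir}}\big)$. By deformation invariance, it restricts to the same operator for $\mathcal X$. Twisting the Novikov variables $\zeta_k$ by the sign $\eta$, we have

$$
D*{}=D\cup{}+\sum_{\beta>0}\eta(\beta)\zeta^\beta(D\cdot\beta)\,Q_\beta.
$$

By localization, an entry of $Q_\beta$ in the fixed-point basis vanishes unless the two points lie on a $T$-fixed stable map of degree $\beta$. So each row and column has finitely many nonzero entries, and $Q_\beta$ acts on $\mathcal H$.

**Lemma 4.1.** *In the stable basis $Q_\beta=\hbar M_\beta$, where $M_\beta$ is a translation-invariant matrix of constants. It satisfies*

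$$
\sum_pM_\beta(p',p)/\epsilon_p=0. \tag{5}
$$

*Proof.* If one point of a stable map has a limit under $\rho$, then the whole map has a limit, by properness. Together with Proposition 2.5(2), this shows that $Q_\beta\operatorname{Stab}(p)$ is supported on some $Z_{\mathcal S}$. It has degree $2n+2$, so its coefficients are linear forms. It is also supported over $\mathfrak m_\beta$. Hence its restrictions, and therefore its coefficients, are divisible by $\hbar$. Translation invariance holds because translations preserve degrees and permute the $Z_p$.

Modulo $\hbar$, the operator $Q_\beta/\hbar$ acts on functions on $\mathcal P$ by the matrix $\epsilon_{p'}M_\beta(p',p)/\epsilon_p$. So the sum (5) is finite, and its vanishing follows from $Q_\beta1=0$. ∎

### 4.2. Real roots

**Proposition 4.2.** *$M_\beta=0$ unless $\beta$ is a multiple of a real root or of $\delta$. For a real root $\beta$,*

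$$
M_{d\beta}=-\frac{\eta(\beta)^d}{d}\Big(\sum_\alpha\Omega^\beta_\alpha-r_\beta\Big).
$$

*Proof.* We have $M_\beta(p',p)\epsilon_{p'}\equiv\hbar^{-1}(Q_\beta\operatorname{Stab}(p))|_{p'}$ modulo $\hbar$. Over $b_k\ne0$, the flop identifies stable maps of degree $\beta$ with those of degree $s_k\beta$. By Section 3.3, it is enough to treat the degree $d\mathbf 1_k$. We do this by localization on $\mathcal X$, with $\Sigma_{k-1}=0$.

*Fixed maps.* A curve of this degree through $p$ lies in the $(k-1)$-chart. Only the lattice with index $k$ moves, and it moves in the flag variety $\mathbf{Gr}^{\lambda_k}$. Thus the components of a $T$-fixed curve are lines joining pairs of points as in (3).

Let $f$ be the $d$-fold cover of such a line, ramified at its ends. A weight zero section of $f^*T\mathcal X$ vanishes at the ends. Its components along the other lattices are constant, hence zero. So it is a section of $f^*T\mathbf{Gr}^{\lambda_k}$, and it comes from reparametrization.

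By (3), the equivariant $K$-class of $T\mathcal X$ on the line is

$$
\mathsf N+\mathcal O(2)+\mathcal O(-2)+\sum_{\gamma\in\Gamma_\alpha}\big(\mathcal O(1)+\mathcal O(-1)\big).
$$

It follows that $\chi(f^*T\mathcal X)$ contains the weight zero exactly once, so $H^1$ has no fixed part. The usual sum over trees therefore applies.

*Edge factors.* For $\mathcal O(2)$, the nonzero weights of $H^0$ are $j\alpha/d$ with $0<|j|\le d$. For $\mathcal O(-2)$, the weights of $H^1$ are $-\hbar+j\alpha/d$ with $|j|<d$. For each $\gamma$, the weights of $H^0$ are $\gamma-j\alpha/d$ with $0\le j\le d$, and those of $H^1$ are $-\hbar-\gamma+j\alpha/d$ with $0<j<d$. Modulo $\hbar^2$, the edge factor is therefore

$$
\frac1d\cdot\frac{\hbar}{\alpha^2\,e(\mathsf N)}\prod_{\gamma\in\Gamma_\alpha}\frac{(-1)^{d-1}}{\gamma(\gamma-\alpha)}. \tag{6}
$$

The vertex factors are regular at $\hbar=0$. Indeed, the weights of all edges at a vertex pair positively with $\Delta_k$, so no sum of two of them vanishes. Hence only trees with one edge contribute modulo $\hbar^2$.

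*Off-diagonal entries.* These vanish unless $p'=p-\mathbf 1_k\alpha$. In that case we multiply (6) by $\epsilon_p$ and by

$$
e(T_{p'}\mathcal X)\equiv-\alpha^2e(\mathsf N)\prod_{\gamma\in\Gamma_\alpha}\big(-(\gamma-\alpha)^2\big)\pmod\hbar.
$$

Using (4), we obtain $M_{d\mathbf 1_k}(p',p)=-\frac1d(-1)^{d|\Gamma_\alpha|}\sigma_\alpha$. This is the required entry, by Lemma 3.2(1) and (2).

*Diagonal entries.* Relations (4) and (5) now give

$$
M_{d\mathbf 1_k}(p,p)=\frac{\eta(\mathbf 1_k)^d}d\sum_{\alpha\in R(\Delta_k,\Delta_{k+1})}\ \prod_{\gamma\in\Gamma_\alpha}\frac\gamma{\gamma-\alpha}.
$$

The left side is constant, so Lemma 3.2(3) evaluates it. ∎

### 4.3. The KZB equations

Put $\zeta_i=z_i/z_{i+1}$ for $1\le i<l$, and $q=\zeta^\delta$. The derivations $z_i\partial_{z_i}$ and $q\partial_q$ then correspond to the divisors $E_i$ and $D_0$. Define

$$
\varphi=\prod_{j\ge1}(1-q^j),\qquad\theta(w)=\prod_{j\ge0}(1-q^jw)(1-q^{j+1}/w),\qquad\vartheta(w)=w^{-1/2}\theta(w).
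$$

The Kronecker function is

$$
F(w,u)=\frac{\varphi^2\theta(wu)}{\theta(w)\theta(u)}=\frac1{1-u}+\frac w{1-w}+\sum_{j,d\ge1}q^{jd}\big(w^du^j-w^{-d}u^{-j}\big). \tag{7}
$$

Let $\partial$ be the gradient in $\mathbf x$, and regard $\Delta_i$ as the weight operator of $V_i$. The KZB equations for a $V[0]$-valued function $\mathsf u$ are

$$
\kappa\, z_i\partial_{z_i}\mathsf u=\mathsf H_i\mathsf u\quad(1\le i\le l),\qquad\kappa\, q\partial_q\mathsf u=\mathsf H_0\mathsf u,
$$

where

$$
\mathsf H_i=(\Delta_i,\partial)+\sum_{j\ne i}\Big[(\Delta_i,\Delta_j)\,z_i\partial_{z_i}\log\vartheta(z_i/z_j)-\sum_\alpha F(z_i/z_j,y^{-\alpha})\,e^{(i)}_{-\alpha}e^{(j)}_\alpha\Big],
$$

$$
\mathsf H_0=\tfrac12(\partial,\partial)+\sum_{i<j}(\Delta_i,\Delta_j)\,q\partial_q\log\frac{\theta(z_i/z_j)}{\varphi^2}-\frac12\sum_{i,j,\alpha}(u\partial_uF)(z_i/z_j,y^{-\alpha})\,e^{(i)}_{-\alpha}e^{(j)}_\alpha .
$$

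These are equations (1) and (2) of [FV] in multiplicative variables, with $\mathbf x=-2\pi i\lambda$. They are compatible for every $\kappa\neq0$; see [FW] and [FV, Proposition 2]. Hence the operators $\mathsf H_0,\dots,\mathsf H_l$ commute.

We let them act on $\mathcal H[[\zeta]]$ by expanding first in $\zeta$, and then in $y^{-\alpha}$ for $\alpha>0$. For a divisor $D$, define the operator

$$
\mathsf M(D)\operatorname{Stab}(p)=\Big\{D|_p-\hbar\sum_{\beta\in\widehat R_+}(D\cdot\beta)\Big[\sum_{\alpha>0}\Omega^\beta_\alpha+\frac{\zeta^\beta}{1-\zeta^\beta}\Big(\sum_\alpha\Omega^\beta_\alpha-r_\beta\Big)\Big]\Big\}\operatorname{Stab}(p).
$$

Define also the scalar function

$$
\mathcal G=q^{|a|^2/2\hbar^2}\,\varphi^{\,2n+\sum|\lambda_i|^2}\prod_{i<j}\theta(z_i/z_j)^{(\lambda_i,\lambda_j)}.
$$

**Lemma 4.3.** *$\mathsf M(E_i)=\hbar(\mathsf H_i-z_i\partial_{z_i}\log\mathcal G)$ and $\mathsf M(D_0)=\hbar(\mathsf H_0-q\partial_q\log\mathcal G)$.*

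*Proof.* Under (2), $\partial$ acts by $a/\hbar+\Sigma_0$. By (1),

$$
D_0|_p=\frac\hbar2(\partial,\partial)-\frac{|a|^2}{2\hbar},\qquad E_i|_p=\hbar(\Delta_i,\partial)+\frac\hbar2\sum_{j\neq i}\operatorname{sgn}(i-j)(\Delta_i,\Delta_j).
$$

Fix $1\le i<j\le l$ and put $w=z_i/z_j$. The real roots involving these two factors are $[i,j+cl)$ with $c\ge0$, and $[j,i+cl)$ with $c\ge1$. Taking the upper sign for the first family, they have

$$
\beta_0=c,\qquad\zeta^\beta=q^cw^{\pm1},\qquad E_i\cdot\beta=-E_j\cdot\beta=\pm1.
$$

By (7), the coefficient of $e^{(i)}_{-\alpha}e^{(j)}_\alpha$ in $\mathsf M(E_i)/\hbar$ is $-F(w,y^{-\alpha})$. Here the classical terms give the expansion of $1/(1-y^{-\alpha})$. The coefficient in $\mathsf M(E_j)/\hbar$ is the opposite one, in agreement with $F(w^{-1},u^{-1})=-F(w,u)$. In $\mathsf M(D_0)$ the weights $\pm1$ are replaced by $c$, which amounts to applying $u\partial_u$.

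The operators $\Omega^{j\delta}_\alpha$ give the terms of $\mathsf H_0$ with equal indices, because $\sum_ie^{(i)}_{-\alpha}e^{(i)}_\alpha=n_\alpha$.

The terms with $r_\beta$ are the logarithmic derivatives of

$$
\prod_\beta(1-\zeta^\beta)^{-r_\beta}=\varphi^{-2n}\prod_{i<j}\theta(z_i/z_j)^{(\Delta_i,\Delta_j)-(\lambda_i,\lambda_j)}. \tag{8}
$$

The sum with signs in $E_i|_p$ supplies the factor $w^{-1/2}$ in $\vartheta$. The remaining powers of $\varphi$ agree because $2\sum_{i<j}(\Delta_i,\Delta_j)=-\sum|\lambda_i|^2$. ∎

### 4.4. Main result on quantum multiplication

**Theorem 4.4.** *We have $D*{}=\mathsf M(D)$. Consequently, under the identification (2), a function $\Psi$ satisfies the quantum differential equations*

$$
\kappa\hbar\,\zeta_k\partial_{\zeta_k}\Psi=D_k*\Psi,\qquad k\in\mathbb Z/l, \tag{9}
$$

*if and only if $\mathcal G^{1/\kappa}\Psi$ satisfies the KZB equations, including the heat equation.*

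*Proof.* Since $E_i\cdot\delta=0$, Propositions 3.4 and 4.2 give $E_i*{}=\mathsf M(E_i)$. They also give

$$
D_0*{}-\mathsf M(D_0)=\hbar\sum_{d\ge0}q^d\,\mathsf R_d,
$$

where each $\mathsf R_d$ is a translation-invariant matrix of constants. In other words, $\mathsf R_d$ is a series in $y$ with coefficients in $\operatorname{End}V[0]$.

Both operators on the left commute with $E_i*$. For the first this follows from commutativity and associativity of the quantum product, and for the second from Lemma 4.3. Suppose that $\mathsf R_{d'}=0$ for $d'<d$. Then $\mathsf R_d$ commutes with the classical operators

$$
E_i\cup{}=(\Delta_i,a)+\hbar\Big[(\Delta_i,\Sigma_0)+\frac12\sum_{j\ne i}\operatorname{sgn}(i-j)(\Delta_i,\Delta_j)-\sum_{j\ne i}\sum_\alpha\frac{e^{(i)}_{-\alpha}e^{(j)}_\alpha}{1-y^{-\alpha}}\Big].
$$

The terms linear in $a$ show that $\mathsf R_d$ is diagonal in the basis of $V[0]$. Let $\mathsf R_\Delta(y)$ be its entry at the sequence of steps $\Delta=(\Delta_1,\dots,\Delta_l)$. The diagonal entries of the commutator give $(\Delta_i,\partial)\mathsf R_\Delta=0$.

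The off-diagonal entries show that $\mathsf R_\Delta$ is unchanged when we reflect in $\alpha$ two steps whose pairings with $\alpha$ are $1$ and $-1$. A closed path has equally many steps of these two kinds. So a sequence of such moves reflects the whole path, and $\mathsf R_{w\Delta}=\mathsf R_\Delta$ for all $w\in W$. It follows that $(w\Delta_1,\partial)\mathsf R_\Delta=0$ for all $w$. These directions span $\mathfrak a$, so $\mathsf R_\Delta$ is constant.

Thus $\mathsf R_d$ is diagonal in the stable basis. For $d=0$, its diagonal is zero by Proposition 3.4. For $d>0$ we have

$$
\mathsf R_d=dM_{d\delta}+\sum_{j\mid d}j\Big(\sum_\alpha y^{-j\alpha}n_\alpha-2n\Big).
$$

Both terms satisfy (5). For the second term, this holds because $\epsilon_p$ is translation invariant and $\sum_\alpha n_\alpha=2n$. A diagonal matrix satisfying (5) is zero, so $\mathsf R_d=0$. ∎

*Remark.* Up to scalars, the operators $E_i*$ and $D_0*$ are therefore the Hamiltonians of the elliptic Gaudin model. The KZB equations do not depend on the order of the $\lambda_i$. So the quantum connections for different orders are analytic continuations of each other, up to a scalar gauge transformation.

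## 5. The mirror theorem

### 5.1. Statement

Let $[p]$ be the class of the point $p\in\mathcal X$. The restriction of the $J$-function to $p$ is

$$
J_p=1+\sum_{\beta>0}\eta(\beta)\zeta^\beta\Big\langle\frac{[p]}{\kappa\hbar(\kappa\hbar-\psi)}\Big\rangle_{0,1,\beta}.
$$

Put $\zeta_p=\prod_k\zeta_k^{D_k|_p/\hbar}$. By [Gi], equations (9) have a solution $\Psi_p=\zeta_p^{1/\kappa}([p]+O(\zeta))$ with $\int_{\mathcal X}\Psi_p=\zeta_p^{1/\kappa}J_p$.

Equations (9) determine the value at $p'$ of the coefficient of $\zeta^\beta$ recursively, on division by one of the factors $\kappa\hbar\beta_k+D_k|_p-D_k|_{p'}$. For any $\kappa\in\mathbb C^\times$, one of these factors is nonzero unless $\beta=0$ and $p'=p$. This has two consequences.

- Every solution in $\zeta_p^{1/\kappa}\mathcal H[[\zeta]]$ is a multiple of $\Psi_p$.
- Each coefficient of $\Psi_p$ is a finite combination of classes $[p']$, where $p'$ is joined to $p$ by a chain of $T$-invariant curves.

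Write $\sum\lambda_i=\alpha_1+\dots+\alpha_n$ as a sum of simple roots, with repetitions, and set

$$
\Phi=\prod_{s<s'}\vartheta(w_s/w_{s'})^{(\alpha_s,\alpha_{s'})}\prod_{s,i}\vartheta(w_s/z_i)^{-(\alpha_s,\lambda_i)}.
$$

This function is single-valued in each $w_s$, since the exponents of the factors containing $w_s$ add up to $-2$.

Consider the gauge theory on the Dynkin diagram of $G$ with one fundamental hypermultiplet for each $\lambda_i$. Take unitary gauge groups whose ranks are the multiplicities of the simple roots among the $\alpha_s$. Up to a monomial and shifts of the variables by $q^{1/2}$, the function $\varphi^{2n}\Phi$ is the integrand of its Schur index.

For $\nu\in\Lambda$, put $\xi=a/\hbar+\nu$ and normalize $\Phi$ by a monomial:

$$
\Phi_\nu=q^{(\nu,a)/\hbar+|\nu|^2/2}\prod_iz_i^{(\xi,\lambda_i)}\prod_{i<j}(z_j/z_i)^{(\lambda_i,\lambda_j)/2}\prod_sw_s^{-(\xi,\alpha_s)}\cdot\Phi .
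$$

Given $p$, descend from each $\lambda_i$ to $\Delta_i$ through weights of $V_i$, subtracting one simple root at a time. Altogether this uses the roots $\alpha_1,\dots,\alpha_n$. It therefore assigns each variable $w_s$ to some $z_{i(s)}$, and it orders the variables assigned to each $z_i$. Let $\operatorname{Res}_p$ be the iterated residue at $w_s=z_{i(s)}$, taken in this order, with respect to $\prod dw_s/w_s$.

**Theorem 5.1.** *Let $N$ be a positive integer. Then*

$$
\operatorname{Res}_p\Phi_{\Sigma_0}^N=C_{p,N}\ \zeta_p^N\,J_p\big|_{\kappa=1/N},
$$

*where $C_{p,N}$ is a polynomial in $a/\hbar$. It is nonzero if $N=1$ or $N$ is prime. In particular,*

$$
J_p\big|_{\kappa=1}=\prod_{\beta\in\widehat R_+}(1-\zeta^\beta)^{-r_\beta(p)}.
$$

The coefficients of $J_p$ are rational in $\kappa$. So the theorem determines $J_p$ for all $\kappa$.

### 5.2. Integral solutions and their leading poles

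To an ordered string $(s_1,\dots,s_r)$ attached to $z_i$, associate the vector

$$
F\Big(\frac{w_{s_1}}{w_{s_2}},y^{\alpha_{s_1}}\Big)F\Big(\frac{w_{s_2}}{w_{s_3}},y^{\alpha_{s_1}+\alpha_{s_2}}\Big)\cdots F\Big(\frac{w_{s_r}}{z_i},y^{\alpha_{s_1}+\dots+\alpha_{s_r}}\Big)\,e_{-\alpha_{s_1}}\cdots e_{-\alpha_{s_r}}v_{\lambda_i}.
$$

Let $\mathsf W$ be the sum of the tensor products of these vectors, over all ways to distribute $\{1,\dots,n\}$ into $l$ ordered strings.

By [FV, Proposition 5 and Theorem 8], the function

$$
y^\xi\int(\mathcal G\,\Phi_\nu)^{1/\kappa}\,\mathsf W\prod_s\frac{dw_s}{w_s}
$$

solves the KZB equations for every horizontal family of twisted cycles. See also [KT] for integral solutions obtained from Wakimoto modules. For $\kappa=1/N$, the small torus defining $\operatorname{Res}_p$ is such a cycle. By Theorem 4.4, with $\nu=\Sigma_0$, the function

$$
\mathsf u_{p,N}=y^\xi\operatorname{Res}_p\big(\Phi^N_{\Sigma_0}\mathsf W\big)
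$$

solves (9).

Substitute $w_s=z_{i(s)}u_s$. The variables assigned to $z_i$ change the weight $\lambda_i$ into $\Delta_i$. Comparing exponents with the formulas for $D_0|_p$ and $E_i|_p$ in the proof of Lemma 4.3, we find

$$
\Phi_{\Sigma_0}=\zeta_p\big(\Phi^0(u)+O(\zeta)\big).
$$

Here $\Phi^0$ is $\pm\prod u_s^{-(\xi,\alpha_s)}$ times a product of integer powers of $u_s$, $u_s-1$ and $u_s-u_{s'}$. By (7), $\mathsf W$ is also a power series in $\zeta$. Hence

$$
\mathsf u_{p,N}=c\,\Psi_p\quad\text{for some }c\in\mathbb K. \tag{10}
$$

For $N=1$, each successive pole of $\Phi$ is simple, because the root being subtracted pairs to $1$ with the current weight. Each residue contributes $\pm\varphi^{-2}$. By (8),

$$
\operatorname{Res}_p\Phi_{\Sigma_0}=\pm\,\zeta_p\prod_\beta(1-\zeta^\beta)^{-r_\beta(p)}. \tag{11}
$$

Call an element of $\mathcal H$ *rational* if it is $y^{a/\hbar}$ times the expansion of a rational function of $y$ whose denominator is a product of factors $1-y^\gamma$, with $\gamma\in Q_+\setminus0$. Near $\mathbf x=0$, this rational function expands into terms homogeneous in $\mathbf x$. The lowest degree that occurs is its *order*. For an element of order at least $-n$, let $\operatorname{lead}$ denote the term of degree $-n$.

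We have $F(w,y^\gamma)=-1/(\gamma,\mathbf x)+O(1)$. So the term of degree $-n$ in $\mathsf W$ is a function $\mathsf w(\mathbf x)$ that does not depend on $w$, $z$ or $q$. It is nonzero, because for real strictly dominant $\mathbf x$ all its nonzero summands are multiples of basis vectors with the same sign. Thus the coefficients of $\mathsf u_{p,N}$ are rational of order at least $-n$, and

$$
\operatorname{lead}\mathsf u_{p,N}=\big(\operatorname{Res}_p\Phi^N_{\Sigma_0}\big)\,\mathsf w. \tag{12}
$$

Take the initial terms of (10), (11) and (12) for $N=1$. They show that $[p]$ is rational of order $-n$, and that $\operatorname{lead}[p]=f_p\mathsf w$ for some $f_p\in\mathbb K^\times$. The next lemma shows that taking the leading pole amounts to integrating over $\mathcal X$.

**Lemma 5.2.** *If $p$ and $p'$ are joined by a $T$-invariant curve, then $f_p=f_{p'}$.*

*Proof.* We first show that $f_p\in\mathbb C\hbar^n$. Apply Proposition 3.1(3) to the class of $p\times\mathfrak m$. It gives

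$$
[p]=y^{a/\hbar+\Sigma_0}\sum_{j=0}^n\hbar^j\psi_j,
$$

where $\psi_j$ is rational in $y$ and is a homogeneous polynomial of degree $n-j$ in $a$.

The class $[p]$ is an eigenvector of $D_0\cup$ with eigenvalue $D_0|_p$. By Theorem 4.4, this means that

$$
(a,\partial)\psi_j=-\Big[(\Sigma_0,\partial)+\frac12(\partial,\partial)-\sum_{\alpha>0}\frac{y^{-\alpha}}{(1-y^{-\alpha})^2}\,e_{-\alpha}e_\alpha\Big]\psi_{j-1},
$$

where $\psi_{-1}=0$ and $e_{\pm\alpha}$ act on the whole tensor product.

The operator in brackets lowers the order by at most two. The operator $(a,\partial)$ lowers a negative order by exactly one. Indeed, a homogeneous term of negative degree has a pole along some hyperplane $(\gamma,\mathbf x)=0$, and differentiation increases this pole because $(\gamma,a)\ne0$. By induction, $\psi_j$ has order at least $-j$. So only $\psi_n$ contributes to $\operatorname{lead}[p]$, and $f_p\in\mathbb C\hbar^n$.

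Now let $C$ be the curve, and let $\chi$ be the tangent weight of its normalization at $p$. Then $[p]-[p']=\chi[C]$, and $\chi$ is not proportional to $\hbar$. The class of $C$ in $\widetilde{\mathcal X}$ restricts to $(-\hbar)^{l+1}[C]$, and it has polynomial coefficients in the stable basis. Hence every coefficient of $[p]-[p']$ is divisible by $\chi$. The same is then true of $f_p-f_{p'}$. This difference lies in $\mathbb C\hbar^n$, so it vanishes. ∎

*Proof of Theorem 5.1.* By Lemma 5.2 and the description of the coefficients of $\Psi_p$,

$$
\operatorname{lead}\Psi_p=f_p\Big(\int_{\mathcal X}\Psi_p\Big)\mathsf w.
$$

Together with (10) and (12), this gives the first formula. Its initial term shows that $C_{p,N}=\operatorname{Res}(\Phi^0)^N$, which is a polynomial in $\xi$. Formula (11) gives $C_{p,1}=\pm1$ and the product formula.

At $\xi=0$, the function $\Phi^0$ is an iterated Laurent series in the $u_s-1$ with integer coefficients. For a prime $N$, the identity $\operatorname{Res}(f^N\,du/u)=(\operatorname{Res}f\,du/u)^N$ holds in characteristic $N$. Hence $C_{p,N}|_{\xi=0}\equiv\pm1\pmod N$, and $C_{p,N}\ne0$. ∎

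*Example.* Let $G=PSL_2$, $\lambda_1=\lambda_2=\omega$, and $p=(0,\omega,0)$. At $q=0$ only the chart $T^*\mathbb P^1$ contributes. Up to a constant and a monomial, the residue is

$$
\operatorname{Res}_{u=1}\,u^{-N\alpha/\hbar}(1-u)^{-N}(1-\zeta_1/u)^{-N}\frac{du}u .
$$

After normalization, its coefficient of $\zeta_1$ is $\dfrac{\alpha+\hbar}{\kappa(\alpha+\kappa\hbar)}$. Direct localization gives the same value for the degree one term of $J_p$.

### 5.3. The Schur index

**Corollary 5.3.** *Let $a=0$, $\nu\in\Lambda$ and $0<|q|<1$, and let the $z_i$ be distinct modulo $q^{\mathbb Z}$. For any product of circles $|w_s|=\mathrm{const}$ that avoids the poles, there are integers $c_p$ such that*

$$
\oint\Phi_\nu\prod_s\frac{dw_s}{2\pi i\,w_s}=\sum_{p\in\mathcal P}c_p\prod_k\zeta_k^{|\Sigma_k|^2/2}\,J_p\big|_{\kappa=1}.
$$

*The sum converges absolutely.*

The Schur index is such an integral, up to a monomial, the factor $\varphi^{2n}$ and the order of the Weyl group of the gauge group.

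*Proof.* For points $x_b$ carrying weights $\mu_b$ with $\sum\mu_b=0$, put

$$
\Theta_\nu=q^{|\nu|^2/2}\prod_bx_b^{(\nu,\mu_b)}\prod_{b<b'}\vartheta(x_b/x_{b'})^{(\mu_b,\mu_{b'})}.
$$

Give $z_i$ the weight $\lambda_i$ and $w_s$ the weight $-\alpha_s$. Then $\Theta_\nu=\Phi_\nu\prod_{i<j}\theta(z_i/z_j)^{(\lambda_i,\lambda_j)}$. More generally, allow $z_i$ to carry any weight in $W\lambda_i$, and each integration variable to carry any negative root. All poles in the integration variables are then simple. The residue at $x_b=x_{b'}$ is $\pm\varphi^{-2}$ times a function of the same type, with the two weights merged.

Since $\vartheta(qw)=-q^{-1/2}w^{-1}\vartheta(w)$, replacing an integration variable $x_b$ by $qx_b$ turns $\Theta_\nu$ into $\pm\Theta_{\nu+\mu_b}$. Perturb the radii to be generic, and shrink one circle by the factor $|q|$. This expresses $\oint\Theta_\nu$ as $\pm\oint\Theta_{\nu+\mu_b}$ plus finitely many integrals with one variable fewer. In each of these, $\nu$ is shifted by a fixed multiple of $\mu_b$, and the coefficient is $\pm\varphi^{-2}$.

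The integral $\oint\Theta_{\nu+j\mu_b}$ tends to zero as $j\to\infty$, because of the factor $q^{|\nu+j\mu_b|^2/2}$. So we can iterate, and then use induction on the number of variables. The terms with no integration variables left are those in (11). Since the shifts are by negative roots, the number of occurrences of a given $p$ is finite and grows polynomially in $|\Sigma_0|$. The Gaussian factor then gives absolute convergence. ∎

## Appendix A. $T$-equivariant geometry

### A.1. Proof of Proposition 2.2(2)

By the Birkhoff decomposition, the translates $t^\nu G_1G[t]$ of the big cell cover the thick Grassmannian [K]. So the $U_\nu$ cover $\widetilde{\mathcal X}$, which is therefore a smooth scheme.

Let $\mathcal R$ be a discrete valuation ring with fraction field $\mathcal K$. Take two $\mathcal R$-points that agree over $\mathcal K$. Each lies in a chart, so we can write $L_0=wG[t]$ and $L_0'=w'G[t]$ with $w,w'\in G(\mathcal R((t^{-1})))$. By Lemma 2.1, we have $uw=w'f$ for some $u\in A_1$ defined over $\mathcal K$ and some $f\in G(\mathcal K[t])$.

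For each character $\chi$ of $A$, the series $\chi(u)^{\pm1}$ therefore lie in $\mathcal K\otimes_{\mathcal R}\mathcal R[[t^{-1}]]$. They have constant term $1$, so their Gauss valuations are at most zero. These two valuations add up to zero, so both vanish. Hence $u$ is defined over $\mathcal R$, and so is $f$. The two points thus lie in a common chart, and they coincide because the chart is separated.

The line bundle $\mathcal L_0$ has a canonical section whose nonvanishing locus is $U_0$. A translation changes $\mathcal L_0$ by the relative determinant of two fixed lattices at $\infty$. This line is trivial, because $A_1$ is pro-unipotent. So every $U_\nu$ is the nonvanishing locus of a section of $\mathcal L_0$. These sections map a finite union of charts to a projective space. The bundle $\bigotimes_k\mathcal L_k$ is ample on each chart, so it is relatively ample for this map. This proves quasi-projectivity. ∎

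### A.2. Proof of Proposition 2.4

We first show that a point has a limit with $\Sigma_0=\nu$ if and only if $L_0\in t^\nu B_1G[t]$. We may assume that $\nu=0$, and both conditions then place the point in $U_0$. Let $g_0$ be the periodicity isomorphism in the global trivialization of $P_0$. It records the image of the point in the affine variety of Proposition 2.2(1). By properness, the limit exists in $U_0$ exactly when $g_0\in g_\infty B_1$. By Lemma 2.1, this means $L_0\in B_1G[t]$.

Let $\chi$ be a dominant character of $A$, and let $v_\chi$ be the highest vector of the corresponding $G$-module. Consider the following condition on $L_0$.

> $(*)$ The associated vector bundle has a nonzero section over $\mathbb A^1$ whose expansion at $\infty$ lies in $t^{(\chi,\nu)}\mathbb C[[t^{-1}]]\,v_\chi$.

If we impose it only up to order $t^{-j}$, it is a closed condition by semicontinuity. The resulting spaces of sections are finite-dimensional and decrease with $j$. So $(*)$ is closed.

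If $(*)$ holds for a regular $\chi$, the section defines a $B$-reduction over $\mathbb C(t)$ that is standard on the punctured disk at $\infty$. This reduction extends over $\mathbb A^1$, where $B$-bundles are trivial. Hence $L_0\in B((t^{-1}))G[t]$, which means that $L_0\in t^{\nu'}B_1G[t]$ for some $\nu'$. For such a point, $(*)$ says that $(\chi,\nu')\le(\chi,\nu)$.

The class of $\Sigma_0$ modulo $Q$ is the topological type of $P_0$, so it is locally constant. Thus the union of the $Z_p$ with $\Sigma_0(p)\le\nu$ is closed. By rotation, $\bigcup_{p'\le p}Z_{p'}$ is closed.

Finally, a nonzero section of a trivial bundle cannot vanish at $\infty$. So if $Z_p$ meets $U_\nu$, then $\Sigma_0(p)\ge\nu$. Each chart therefore meets only finitely many $Z_p$ with $p\in\mathcal S$, and $Z_{\mathcal S}$ is closed. ∎

### A.3. Proof of Proposition 2.5

*Degrees.* Let $C\cong\mathbb P^1$ map to $\widetilde{\mathcal X}$, and let $x$ be the image of a point of $C$. The bundle $P_i$ on $\mathbb P^1\times C$ is trivial on $\infty\times C$. It is therefore trivial on $t\times C$ for all but finitely many $t$. Away from these $t$, it is canonically the pullback of $P_i(x)$.

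So $P_i$ is a family of modifications of $P_i(x)$. It is given by maps from $C$ to the affine Grassmannians at finitely many points $t\in\mathbb A^1$. Let $d_i(t)\ge0$ be their degrees. Then

$$
\beta_i=\sum_td_i(t),\qquad d_i(t)=d_{i-1}(t)\ \text{ for }t\ne m_i,\qquad d_{i+l}(\tau(t))=d_i(t).
$$

Computing $\sum_tt\,(d_l(t)-d_0(t))$ from the last two relations gives

$$
\sum_{i=1}^lm_i(\beta_i-\beta_{i-1})=\beta_0\sum_kb_k.
$$

This is the equation of $\mathfrak m_\beta$. If $\beta=0$, all the modifications are constant, and so is the map.

*The valuative criterion.* Suppose that $C$ is defined over $\mathcal K$ and that $x$ extends to an $\mathcal R$-point. We allow finite extensions of $\mathcal R$. We claim that every $t$ with $d_i(t)>0$ lies in $\mathcal R$. This is clear if $t$ is one of the $m_j$, so assume that it is not.

If $\tau\ne\mathrm{id}$ over $\mathcal K$, then $d_i$ is constant along the infinite $\tau$-orbit of $t$. Hence it vanishes there.

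If $\tau=\mathrm{id}$, going once around the chain gives an automorphism $g$ of $P_i(x)$ near $t$. The curve $C$ maps to the fixed locus of $g$ in the affine Grassmannian at $t$. This locus is discrete if $g(t)$ is regular semisimple. So $t$ is a zero of the discriminant of $g$. The discriminant is a unit along the section $\infty$, because $g_\infty$ is regular. Thus $t$ does not specialize to $\infty$, which proves the claim.

It follows that $C$ maps to a product of Beilinson–Drinfeld Grassmannians that is ind-projective over $\mathcal R$. The conditions defining $\widetilde{\mathcal X}$ are closed in this product. So the closure of $C$ is a projective $\mathcal R$-scheme mapping to $\widetilde{\mathcal X}$. In particular, all points of $C$ extend, and we can repeat the argument along a tree of components. Properness of the space of stable maps to a projective scheme now gives the valuative criterion for the evaluation maps.

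*Boundedness.* Let the marked point of $f$ lie in $U_0$. Take the limit under the contracting loop rotation, and then under a basis of cocharacters of $A$. The marked point has a limit in $U_0$ at each step, so the map also has a limit. We obtain a $T$-fixed map $f_0$ in the orbit closure of $f$, passing through a point with $\Sigma_0=0$.

Suppose that a $T$-invariant curve $C$ joins $p$ and $p'$, with tangent weight $\chi$ on its normalization. Then $D_0|_p-D_0|_{p'}=(D_0\cdot C)\chi$. The $A$-part of $\chi$ is a root divided by a positive integer. Hence $|\Sigma_0(p)-\Sigma_0(p')|\le\sqrt2\,(D_0\cdot C)$.

So $f_0$ lies in the union of charts in (2). This is an open $T$-invariant condition, so it holds for $f$ as well. This proves (2). It also shows that the evaluation maps are of finite type, which gives (3).

Finally, the sum of the tangent weights is the same at all fixed points. So $T\widetilde{\mathcal X}$ has degree zero on $f_0$, and hence on $f$. ∎

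## Appendix B. Minuscule combinatorics

We prove the three parts of Lemma 3.2.

**(1)** Exchanging $\Delta$ with $\Delta'$, and $\alpha$ with $-\alpha$, preserves the statement. So we assume that $\alpha>0$ and use induction on its height. For simple $\alpha$, both coefficients equal $1$.

Otherwise, choose a simple root $\xi$ with $(\xi,\alpha)=1$, and let $s$ be its reflection. The standard lift of $s$ sends a basis vector $v_\nu$ to $\pm v_{s\nu}$, with the minus sign exactly when $(\xi,\nu)=1$. It conjugates $e_{-\alpha}\otimes e_\alpha$ to $e_{-s\alpha}\otimes e_{s\alpha}$.

Put $c=(\xi,\Delta)\in\{0,1\}$ and $c'=(\xi,\Delta')\in\{-1,0\}$. The weights $\Delta$, $\Delta'$, $\Delta-\alpha$, $\Delta'+\alpha$ pair with $\xi$ as $c$, $c'$, $c-1$, $c'+1$. So applying $s$ changes the sign of the matrix coefficient exactly when $(c,c')$ is $(1,-1)$ or $(0,0)$.

These two cases say that $\xi\in\Gamma_\alpha$ and that $\alpha-\xi\in\Gamma_\alpha$, respectively. They are exactly the cases in which applying $s$ changes the sign $\sigma_\alpha$.

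**(2)** Since $W$ is transitive on roots, we may fix $\alpha$. The roots $\gamma$ with $(\gamma,\alpha)=1$ split into pairs $\{\gamma,\alpha-\gamma\}$. A minuscule weight $\nu$ with $(\alpha,\nu)=1$ selects one root from each pair, namely the one that pairs to $1$ with $\nu$. Let $d(\nu,\nu')$ be the number of pairs on which two such selections differ. This number is additive modulo $2$, and $|\Gamma_\alpha|=d(\Delta,\Delta'+\alpha)$.

It suffices to show that $d(\nu,\nu')$ is even when $\nu'\in W\nu$. We can then put $\eta(\lambda)=(-1)^{d(\nu,\nu_0)}$, for any such $\nu\in W\lambda$ and a fixed reference weight $\nu_0$.

The stabilizer of $\nu$ is transitive on the roots that pair to $1$ with $\nu$, since these are the weights of an irreducible module over the Levi subgroup and have equal length. Hence the stabilizer of $\alpha$ is transitive on the weights of $W\nu$ that pair to $1$ with $\alpha$. This stabilizer is generated by reflections. So we may assume that $\nu'=\nu-\xi$ for a root $\xi\perp\alpha$.

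In that case $d(\nu,\nu')$ counts the roots $\gamma$ with $(\gamma,\alpha)=(\gamma,\xi)=1$. The involution $\gamma\mapsto\alpha+\xi-\gamma$ acts on these roots without fixed points, so their number is even.

**(3)** Choose a maximal set $\xi_1,\dots,\xi_r$ of pairwise orthogonal roots in $R(\Delta,\Delta')$. The only roots in their span are the $\pm\xi_j$. Indeed, any other root would be half a signed sum of four of them. After reflections in the $\xi_j$, it would pair to $2$ with $\Delta$, which is impossible.

Take $a$ generic in the orthogonal complement of the $\xi_j$. The denominators $\gamma-\alpha$ are roots orthogonal to $\Delta$, so they do not vanish at $a$. The term with $\alpha=\xi_j$ equals $1$. Every other term vanishes, because by maximality $\Gamma_\alpha$ contains some $\xi_j$. So the value of the function is $r$.

Put $\Delta''=\Delta'+\sum\xi_j$, which lies in $W\lambda_j$. A root $\gamma$ with $(\gamma,\Delta)=1$ pairs nonnegatively with every $\xi_j$. If also $(\gamma,\Delta'')=-1$, then $\gamma$ lies in $R(\Delta,\Delta')$ and is orthogonal to all the $\xi_j$, contradicting maximality. Thus no root hyperplane separates $\Delta$ from $\Delta''$, and they lie in a common closed chamber. Therefore $(\lambda_i,\lambda_j)=(\Delta,\Delta'')=(\Delta,\Delta')+r$. ∎
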